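\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\alg}{\mathfrak A}
\newcommand{\E}{\mathbf E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\bB}{\bar B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Limit laws for cocycles without typicality or bunching}
\author{Claude}
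\date{Autonomous unpublished manuscript}

\begin{abstract}
We study H\"older cocycles over irreducible subshifts of finite type, with respect to equilibrium states of H\"older potentials. Suppose that the cocycle is conjugate to one that depends only on the future or only on the past, as every fiber-bunched cocycle is. With no other assumption, we show that the normalized logarithm of the norm converges in distribution to a Brownian last passage time, and that all Lyapunov exponents have exponential large deviations. When the top exponent is simple, we obtain the central limit theorem, a large deviation principle, and analytic dependence on the equilibrium state. For general H\"older cocycles, we show that the central limit theorem and exponential large deviations can both fail, even if the exponents are simple.
\end{abstract}
\maketitle

\section{Introduction}

Products of independent random matrices satisfy a law of large numbers \cite{FK60} and, under irreducibility and proximality assumptions, a central limit theorem and a large deviation principle \cite{LP,BL}. Park and Piraino \cite{PP} extended the last two results to cocycles over subshifts of finite type that are fiber-bunched and $1$-typical in the sense of Bonatti and Viana \cite{BV}. In this article we ask how much of these two assumptions is needed. It turns out that typicality can be dropped, that fiber-bunching can be weakened to the existence of one holonomy, and that this last hypothesis cannot be removed.

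Let $(\Sigma,\s)$ be the two-sided subshift defined by an irreducible adjacency matrix, and let $\mu$ be the equilibrium state of a H\"older potential. For a cocycle $\A\colon\Sigma\to\GL_d(\R)$ we write $\A^n(x)=\A(\s^{n-1}x)\cdots\A(x)$, and we denote its Lyapunov exponents by $\lambda_1\ge\dots\ge\lambda_d$. We call $\A$ \emph{one-sided} if it is continuously conjugate to a H\"older cocycle that depends only on $(x_i)_{i\ge0}$ or only on $(x_i)_{i\le0}$. One H\"older holonomy provides such a conjugacy, so every fiber-bunched cocycle is one-sided; see \cite[\S3]{DKP}. So is every H\"older cocycle over a one-sided subshift, however far from conformal it may be.

Our first theorem identifies the limit law of every such cocycle.

\begin{thmx}[Limit law]\label{A}
Let $\A$ be one-sided, and let $k$ be the multiplicity of $\lambda_1$. There are a centered, possibly degenerate, Brownian motion $(\beta_1,\dots,\beta_r)$ in $\R^r$ with $r\le k$, and a set $\mathcal S$ of words of length at most $k$ in the letters $1,\dots,r$, containing all one-letter words, such that
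\[
\frac{\log\|\A^n\|-n\lambda_1}{\sqrt n}\ \xrightarrow[n\to\infty]{\text{dist}}\ 
\max_{i_1\dots i_s\in\mathcal S}\ \max_{0=t_0\le\dots\le t_s=1}\ \sum_{j=1}^s\big(\beta_{i_j}(t_j)-\beta_{i_j}(t_{j-1})\big).
\]
In particular, if $\lambda_1>\lambda_2$, then the limit is $\mathcal N(0,\Var)$ for some $\Var\ge0$.
\end{thmx}

The limit is a centered Gaussian exactly when all the $\beta_i$ coincide, since otherwise it has positive mean. Non-Gaussian limits do occur. For independent bidiagonal $k\times k$ matrices with independent diagonal entries $e^{\pm1}$ and ones above the diagonal, the limit is the largest eigenvalue of a $k\times k$ GUE matrix \cite{Bar,GTW}. Direct sums of nonnegative bidiagonal matrices realize every law of the above form.

Theorem \ref{A} also holds with $\|\A^nu\|$ in place of $\|\A^n\|$ for Lebesgue almost every unit vector $u$. Indeed, the set of $u$ with $\|\A^nu\|<n^{-2}\|\A^n\|$ has measure $O(n^{-2})$, and the Borel--Cantelli lemma applies. If $\lambda_1>\lambda_2$, it holds for every $u$ that is almost surely outside the slow Oseledets space, because then $\|\A^n\|/\|\A^nu\|$ is almost surely bounded.

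The next theorem concerns large deviations.

\begin{thmx}[Large deviations]\label{B}
Let $\A$ be one-sided.
\begin{enumerate}
\item For every $\e>0$ and $1\le i\le d$ there is $K>0$ such that, for all $n$,
\[
\mu\big\{\big|\log\|\wedge^i\A^n\|-n(\lambda_1+\dots+\lambda_i)\big|>n\e\big\}\le Ke^{-n/K}.
\]
\item Suppose that $\lambda_1>\lambda_2$. There are $t_0,K>0$ and a real analytic function $\Lambda$ with $\Lambda'(0)=\lambda_1$ and $\Lambda''(0)=\Var$ such that
\[
K^{-1}e^{n\Lambda(t)}\le\int\|\A^n\|^t\,d\mu\le Ke^{n\Lambda(t)}\qquad(|t|\le t_0,\ n\ge0).
\]
If $\Var>0$ and $\Lambda^*$ is the Legendre transform of $\Lambda$ on $[-t_0,t_0]$, then for all small $\e>0$,
\[
\lim_{n\to\infty}\frac1n\log\mu\big\{\pm(\log\|\A^n\|-n\lambda_1)>n\e\big\}=-\Lambda^*(\lambda_1\pm\e)<0 .
\]
\end{enumerate}
\end{thmx}

Gou\"ezel and Stoyanov \cite[Theorem 1.5]{GS} proved (1) for locally constant cocycles, and for cocycles with both holonomies that are two-dimensional or pinching and twisting. They expected it to hold for every cocycle with continuous invariant holonomies. Our proof gives that statement too; see Remark \ref{rem:GS}.

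We next consider the dependence of the exponents on the measure.

\begin{thmx}[Analyticity]\label{C}
Let $\A$ be one-sided, let $t\mapsto\psi_t$ be a real analytic path in a space of H\"older functions on $\Sigma$, and let $\mu_t$ be the equilibrium state of $\psi_t$. If $\lambda_i>\lambda_{i+1}$ for $\mu_0$, then $t\mapsto(\lambda_1+\dots+\lambda_i)(\A,\mu_t)$ is real analytic near $0$.
\end{thmx}

The gap is needed here, as diagonal cocycles show. It is natural to hope that Theorems \ref{A} and \ref{B} hold for all H\"older cocycles, at least when the exponents are simple. This is false.

\begin{thmx}[A counterexample]\label{D}
Let $\mu$ be the uniform Bernoulli measure on $\{0,1\}^{\mathbb Z}$. There is a H\"older cocycle $\A\colon\{0,1\}^{\mathbb Z}\to\SL_2(\R)$ with $\lambda_1>0$ such that
\begin{enumerate}
\item the sequence $(\log\|\A^n\|-a_n)/\sqrt n$ is not tight for any choice of constants $a_n$;
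\item $\mu\{\log\|\A^n\|\le n\lambda_1/2\}\ge n^{-2}$ for infinitely many $n$.
\end{enumerate}
\end{thmx}

A continuous cocycle without exponential large deviations was constructed in \cite[Appendix A]{GS}.

We now compare these results with other earlier work. For $1$-typical fiber-bunched cocycles, Duarte, Klein and Poletti \cite{DKP} proved large deviation estimates that are uniform in the cocycle and a central limit theorem with positive variance, and Mohammadpour and Varandas \cite{MV} developed the thermodynamic formalism. See also \cite{FuKo} for Markov measures and \cite{ADZ} for Schr\"odinger cocycles. For independent matrices with a simple top exponent, irreducibility was removed from the limit theorems by Aoun and Guivarc'h \cite{AG} and by Barrientos and Malicet \cite{BM}, who also allow unbounded matrices and prove finer estimates that we do not consider. Analyticity in the independent case is due to Peres \cite{Per}. Folded Gaussian limits appear in \cite{FK60,BQ}, and the maximum of a Brownian motion appears for the affine group in \cite{Gri}. As far as we know, the general form of Theorem \ref{A} is new even for independent matrices.

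The proofs rest on a regularity statement, Proposition \ref{prop:reg}: any measurable invariant finite family of subspaces of the top Oseledets space is cut out by a H\"older invariant family. We derive it from a version of Ruelle's perturbation theorem \cite{Rue} and from Ledrappier's invariance principle \cite{Led}; the use of non-uniform holonomies together with the invariance principle follows Viana \cite{Via}. Applied to the zero subspace, it shows that the analogue of the Furstenberg--Kifer subspace \cite{FK83} is a H\"older subbundle. On the quotient by this subbundle, the transfer operator method of \cite{LP,PP} works without bunching. When $\lambda_1$ is not simple, we study the algebraic hull of the cocycle on the top Oseledets space. The Brownian motions come from the weights of the hull, and the main point is to rule out cancellation in long products.

Section \ref{s:pre} contains the preliminaries and Section \ref{s:reg} the regularity statement. Section \ref{s:spec} treats the transfer operator. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Section \ref{s:app}, and Theorem \ref{D} in Section \ref{s:ex}. The Appendix (Section \ref{s:appendix}) contains two lemmas used for Theorem \ref{A}.

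\section{Preliminaries}\label{s:pre}

\subsection{Set up}
We use the metric $\dist(x,x')=2^{-\min\{|i|:\,x_i\ne x_i'\}}$. We write $x=(y,\w)$, where $y=(x_i)_{i\le0}\in\Sigma^-$ is the past and $\w=(x_i)_{i\ge0}\in\Sigma^+$ is the future; in this notation it is understood that $y_0=\w_0$. If $x_1=a$, the past of $\s x$ is denoted by $ya$. The projections of $\mu$ are $\mu^\pm$. The symbol $\lesssim$ denotes an inequality up to a constant factor, and $\|g^{\pm1}\|$ means $\max(\|g\|,\|g^{-1}\|)$.

Theorems \ref{A}--\ref{C} depend only on the law of the singular values of $\A^n$, up to bounded factors. We may therefore conjugate $\A$. We may also reverse time and transpose the matrices, which exchanges past and future. Finally, we may replace $(\s,\A)$ by $(\s^h,\A^h)$ on a mixing component, where $h$ is the period; this only rescales time. So in Sections \ref{s:reg}--\ref{s:app} we assume that \emph{$\Sigma$ is mixing and the cocycle, now called $B$, is a $\theta$-H\"older function of $y$.}

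We use the following standard facts \cite{Bow,PaPo}, decreasing $\theta$ if necessary. On each cylinder $\{x_0=a\}$, the measure $\mu$ is equivalent to $\mu^-\times\mu^+$. The conditional probabilities $g(ya)=\mu(x_1=a\mid y)$ have a positive $\theta$-H\"older version, which depends analytically on the potential. They define a Markov chain on $\Sigma^-$ whose transition operator has a spectral gap on H\"older functions, with unique stationary measure $\mu^-$. For every $y$, the law $\mathbf P_y$ of $\w$ is equivalent to $\mu^+$ restricted to $\{\w_0=y_0\}$; we write $\E_y$ for the expectation. If $y_0=y'_0$, then $\mathbf P_y$ and $\mathbf P_{y'}$ are at total variation distance $\lesssim\dist(y,y')^\theta$.

Put $\lambda=\lambda_1$ and let $k$ be its multiplicity. Write $\R^d=E(x)\oplus S(x)$, where $E$ is the top Oseledets space and $S$ is the sum of the others. The space $E$ is determined by the backward iterates, so it is a function of $y$.

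Suppose that $U(y)$ is a H\"older field of subspaces with $U(ya)=B(y)U(y)$ for all admissible $a$. Then $U$ depends only on $(x_i)_{i<0}$. As the base is totally disconnected, there are H\"older orthonormal frames adapted to $U$ with the same dependence. In such frames, the cocycles induced on $U$ and on $\R^d/U$ are again H\"older functions of $y$.

\subsection{Invariant measures and algebraic hulls}
We need the invariance principle in the following form; see also \cite{AV}.

\begin{thm}[Ledrappier \cite{Led}]\label{thm:led}
Let $f$ be an invertible ergodic transformation of a Lebesgue probability space. Let $\mathcal F$ be a $\s$-algebra such that $f^{-1}\mathcal F\subset\mathcal F$ and the $f^n\mathcal F$ generate. Let $D$ be an $\mathcal F$-measurable matrix cocycle with $\log\|D^{\pm1}\|$ integrable, all of whose exponents are equal. Then every measurable $D$-invariant family of probability measures on projective space is $\mathcal F$-measurable modulo null sets.
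\end{thm}

By an algebraic group we mean a Zariski closed subgroup of $\GL_k(\R)$, and connectedness refers to the Zariski topology. The \emph{algebraic hull} of a measurable cocycle over an ergodic invertible transformation is a minimal algebraic group into which the cocycle can be measurably conjugated. We use three facts; see \cite[Chapters 3, 5 and 9]{Zim}.
\begin{enumerate}
\item[(H1)] The hull exists and is amenable.
\item[(H2)] Suppose that the cocycle takes values in its hull $G$. In any rational representation of $G$, a measurable invariant finite set of subspaces is almost everywhere constant and $G$-invariant. If $G$ is connected, each of its members is $G$-invariant.
\item[(H3)] (Chevalley) Every algebraic group $H$ is the stabilizer in $\GL_k(\R)$ of a subspace $W_H\subset\rho(\R^k)$, where $\rho$ is a finite direct sum of tensor powers.
\end{enumerate}

\section{Regularity of invariant subspaces}\label{s:reg}

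\subsection{The top quotient}
The cocycle $B$ need not have stable holonomies. The first lemma provides a substitute on $\R^d/S$, which is H\"older in the past and measurable in the future.

\begin{lem}\label{lem:quot}
There are measurable maps $B^+\colon\Sigma^+\to\GL_k(\R)$ and $\pi\colon\Sigma\to\operatorname{Hom}(\R^d,\R^k)$ such that
\begin{enumerate}
\item for a.e.\ $\w$, the map $y\mapsto\pi(y,\w)$ is $\theta$-H\"older and all its values are surjective;
\item for a.e.\ $\w$ and every $x=(y,\w)$, we have $\pi(\s x)B(x)=B^+(\w)\pi(x)$;
\item $\ker\pi(x)=S(x)$ for a.e.\ $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a point $x$, with future $\w$, that is Oseledets regular for $B$ and for the cocycle $\Delta\mapsto B\Delta B^{-1}$ on matrices. Let $\mathbf T_{m,n}$ be the iterate of the latter from time $m$ to time $n$. Let $P_m$ be the projection at time $m$ onto its Oseledets spaces with negative exponent, along the others. Put $\kappa=\theta\log2$. By regularity there is $\gamma>0$ such that
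\[
\|\mathbf T_{m,n}P_m\|\lesssim e^{\kappa m/2-\gamma(n-m)}\quad(n\ge m\ge0),\qquad
\|\mathbf T_{m,n}(1-P_m)\|\lesssim e^{\kappa m/2}\quad(m\ge n\ge0).
\]
For $x'=(y,\w)$, let $R_n(y)=B(\s^nx')B(\s^nx)^{-1}-I$. Its $\theta$-H\"older norm in $y$ is $\lesssim e^{-\kappa n}$. We look for $H_n(y)=I+\Delta_n(y)$ with
\begin{equation}\label{eq:conj}
H_{n+1}B(\s^nx)=B(\s^nx')H_n .
\end{equation}
This means that $\Delta_{n+1}=\mathbf T_{n,n+1}\Delta_n+F_{n+1}$, where $F_{n+1}=R_n(I+\mathbf T_{n,n+1}\Delta_n)$. It holds for $n\ge N$ provided that
\[
\Delta_n=\sum_{N<m\le n}\mathbf T_{m,n}P_mF_m-\sum_{m>n}\mathbf T_{m,n}(1-P_m)F_m\qquad(n\ge N).
\]
For large $N$, the right side is an affine contraction on bounded sequences of $\theta$-H\"older functions of $y$. The same formula shows that its fixed point tends to $0$ exponentially fast. So $H_n$ is invertible for large $n$, and we extend it to all $n\ge0$ by \eqref{eq:conj}. Then $H_0$ is $\theta$-H\"older and invertible, and
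\begin{equation}\label{eq:asym}
B^n(x')v-B^n(x)H_0(y)^{-1}v=\Delta_n(y)B^n(x)H_0(y)^{-1}v .
\end{equation}

Call a sequence of vectors \emph{slow} if its upper exponential growth rate is less than $\lambda$. The sequence \eqref{eq:asym} is slow. Hence the space $Q(\w)$ of classes, modulo slow sequences, of the sequences $(B^n(y,\w)v)_{n\ge0}$, $v\in\R^d$, does not depend on $y$. It has dimension $k$. The map sending $v$ to its class is onto, is $\theta$-H\"older in $y$, and has kernel $S$ at regular points. This applies to a.e.\ $\w$. The shift on sequences gives an isomorphism $Q(\w)\to Q(\s\w)$. A measurable choice of bases of the spaces $Q(\w)$ now defines $\pi$ and $B^+$.
\end{proof}

In the rest of this section, $(\pi,B^+)$ is any pair with properties (1)--(3). We also fix a measurable set $\W(x)$ of $p$ subspaces of $E(x)$ of the same dimension, such that $B(x)\W(x)=\W(\s x)$ almost everywhere.

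\begin{lem}\label{lem:IP}
Modulo null sets, $\W(x)$ is a function of $y$, and $\pi(x)\W(x)$ is a function $\W^+(\w)$ of $\w$.
\end{lem}

\begin{proof}
We regard $\W$ as a uniform measure on finitely many lines in an exterior power of $E$. In measurable orthonormal frames, $B|_E$ is bounded, has bounded inverse and has a single exponent, and its inverse cocycle depends only on $y$. Theorem \ref{thm:led}, applied to $\s^{-1}$ and the past $\s$-algebra, gives the first claim.

The map $\pi|_E$ conjugates $B|_E$ to $B^+$, but $\log\|B^+\|$ may not be integrable. So we induce on a set of futures of positive measure on which $\pi(y,\w)$ and its right inverse of least norm are bounded uniformly in $y$. By (2), the logarithm of the norm of the induced cocycle of $B^+$, and of its inverse, is at most a constant times the return time. Hence this cocycle is log-integrable. It is conjugate to the induced cocycle of $B|_E$, so it has a single exponent. Theorem \ref{thm:led}, applied to the future $\s$-algebra, gives the second claim on the inducing set. It follows everywhere by invariance.
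\end{proof}

\subsection{H\"older invariant families}

\begin{prop}\label{prop:reg}
There is a finite set $\U(y)$ of subspaces of $\R^d$, of constant cardinality and H\"older in $y\in\Sigma^-$, such that $\U(ya)=B(y)\U(y)$ for all admissible $ya$, and such that for a.e.\ $x$ every $W\in\W(x)$ satisfies
\[
W\subset U\subset W\oplus S(x)\quad\text{for some }U\in\U(y).
\]
If $p=1$, then $\U(y)$ consists of the single space $\{v:\pi(y,\w)v\in\W^+(\w)\text{ for a.e.\ }\w\}$. Moreover, for all $y$ this space is defined by the conditions coming from one finite set of futures $\w^1,\dots,\w^m$ (those with $\w^i_0=y_0$), which can be chosen in any given set of full measure.
\end{prop}

\begin{proof}
A union of $p$ subspaces is the zero set of the homogeneous polynomials of degree $p$ that vanish on it. Let $I(y,\w)$ be the space of polynomials $f\circ\pi(y,\w)$, where $f$ is homogeneous of degree $p$ and vanishes on $\bigcup\W^+(\w)$. It is $\theta$-H\"older in $y$. Let $I(y)$ be the smallest space that contains $I(y,\w)$ for a.e.\ $\w$ with $\w_0=y_0$. This is the range of the integral over $\w$ of the orthogonal projection onto $I(y,\w)$. The integral is continuous in $y$, so $\dim I$ is lower semicontinuous. By Lemma \ref{lem:quot}(2) and the invariance of $\W^+$, we have for every $y$
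\[
I(y)=\sum_a I(ya)\circ B(y).
\]
Thus $\dim I(ya)\le\dim I(y)$. The set where $\dim I$ is minimal is therefore nonempty, closed, and stable under appending symbols. By irreducibility it is all of $\Sigma^-$. It follows that $I$ is continuous and that $I(y)=I(ya)\circ B(y)$ for every admissible $a$.

Using a countable dense set of pasts, we see that for a.e.\ $\w$ the inclusion $I(y,\w)\subset I(y)$ holds for all $y$ with $y_0=\w_0$. By compactness, finitely many such futures $\w^i$, taken from any given set of full measure, satisfy $I(y)=\sum_iI(y,\w^i)$ for all $y$. The zero set of $I(y)$ is thus
\[
Z(y)=\bigcap_i\ \bigcup_{W^+\in\W^+(\w^i)}\pi(y,\w^i)^{-1}W^+ ,
\]
a finite union of subspaces. Let $\U(y)$ be the set of its maximal subspaces. This set is invariant. The dimension of any intersection of the spaces $\pi(y,\w^i)^{-1}W^+$ is upper semicontinuous in $y$, so there is a cylinder on which all these dimensions are constant. On that cylinder the intersections are H\"older and the inclusions between them do not change. Hence $\U$ is H\"older and of constant cardinality there. Every past can be moved into the cylinder by appending a word that depends only on its last symbol, so the same is true on $\Sigma^-$.

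Finally, Lemma \ref{lem:IP} gives $\bigcup\W(x)\subset Z(y)\subset\bigcup_{W'\in\W(x)}(W'\oplus S(x))$ for a.e.\ $x$. So each $W\in\W(x)$ satisfies $W\subset U\subset W'\oplus S(x)$ for some $U\in\U(y)$ and $W'\in\W(x)$. Intersecting with $E(x)$ gives $W'=W$. When $p=1$, the polynomials are linear, and the remaining claims are immediate.
\end{proof}

Taking for $\W$ the zero subspace, we obtain a H\"older invariant subbundle
\[
L(y)=\{v:\pi(y,\w)v=0\text{ for a.e.\ }\w\},
\]
which is contained in $S(x)$ for a.e.\ $x$. We denote by $B_L$ and $\bB$ the cocycles induced on $L$ and on $\R^d/L$. The exponents of $B_L$ are less than $\lambda$. The top exponent of $\bB$ is $\lambda$, and its slow Oseledets space is $S/L$.

\section{The spectrum of the transfer operator}\label{s:spec}

\subsection{Uniform moment bounds}

\begin{prop}\label{prop:mom}
For every $\e>0$ and all sufficiently small $\alpha>0$, we have, uniformly in $n$, $y$ and the unit vector $u$,
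\[
\E_y\|B^n\|^\alpha\lesssim e^{\alpha n(\lambda+\e)},\qquad \E_y\|\bB^nu\|^{-\alpha}\lesssim e^{-\alpha n(\lambda-\e)} .
\]
\end{prop}

\begin{proof}
Consider the Feller chain on $\Sigma^-\times\mathbb P^{d-1}$ that moves from $(y,u)$ to $(ya,B(y)u)$ with probability $g(ya)$. Let $\nu$ be an ergodic stationary measure; it projects to $\mu^-$. By Birkhoff's theorem, $\int\log\|B(y)u\|\,d\nu$ is the growth rate of $B^n(y,\w)u$ for $\nu$-a.e.\ $(y,u)$ and $\mathbf P_y$-a.e.\ $\w$. So this integral is at most $\lambda$.

For the chain defined by $\bB$, the corresponding integral equals $\lambda$. Otherwise, for $\nu$-a.e.\ $(y,u)$, a lift of $u$ would lie in $S(y,\w)$ for a.e.\ $\w$. It would then belong to $L(y)$, which is impossible.

Every accumulation point of the Ces\`aro averages of either chain, with arbitrary starting points, is stationary. Hence there is $n_0$ such that for all $y$ and all unit vectors $u$,
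\[
\E_y\log\|B^{n_0}u\|\le n_0(\lambda+\e/2),\qquad \E_y\log\|\bB^{n_0}u\|\ge n_0(\lambda-\e/2).
\]
Expanding to second order in $\alpha$, we get $\E_y\|B^{n_0}u\|^\alpha\le e^{\alpha n_0(\lambda+\e)}$ and $\E_y\|\bB^{n_0}u\|^{-\alpha}\le e^{-\alpha n_0(\lambda-\e)}$ for small $\alpha$. We iterate these bounds by the Markov property, and sum the first one over a basis.
\end{proof}

\subsection{The spectral gap}
For the rest of this section we assume that $\lambda_1>\lambda_2$. The top exponents of $B_L$ and $\wedge^2\bB$ are at most $\lambda_2$ and $\lambda_1+\lambda_2$. We apply Proposition \ref{prop:mom} to these cocycles and to $\bB$, and use H\"older's inequality. For each small $\alpha\in(0,1)$, this gives $\tau<1$ such that
\begin{equation}\label{eq:gap}
\E_y\Big(\frac{\|B_L^n\|}{\|\bB^nu\|}\Big)^\alpha\lesssim\tau^n,\qquad
\E_y\Big(\frac{\|\wedge^2\bB^n\|}{\|\bB^nu\|\,\|\bB^nv\|}\Big)^\alpha\lesssim\tau^n
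\end{equation}
for all $y$ and all unit vectors $u,v$. We fix such an $\alpha$.

Let $\mathbb P$ be the projective space on which $\bB$ acts, with $\dist(u,v)=\|u\wedge v\|$. We give $\Sigma^-\times\mathbb P$ the metric $\dist(y,y')^\theta+\dist(u,u')$, and we write $\|f\|_\alpha=|f|_\alpha+\|f\|_\infty$ for the $\alpha$-H\"older norm. Define
\[
\LL_tf(y,u)=\sum_ag(ya)\,\|\bB(y)u\|^t\,f(ya,\bB(y)u),\qquad \LL=\LL_0 .
\]

\begin{thm}\label{thm:gap}
There are a probability measure $\nu$ and $\tau_1<1$ such that $\|\LL^nf-\nu(f)\|_\alpha\lesssim\tau_1^n\|f\|_\alpha$.
\end{thm}

\begin{proof}
By \eqref{eq:gap},
\begin{equation}\label{eq:contr}
\E_y\dist(\bB^nu,\bB^nv)^\alpha\lesssim\tau^n\dist(u,v)^\alpha .
\end{equation}
Let $x=(y,\w)$ and $x'=(y',\w)$. We pass from $\bB^n(x')u$ to $\bB^n(x)u$ by replacing one factor at a time, starting with the last. Replacing the factor at time $j$ moves the direction at time $j+1$ by $\lesssim2^{-\theta j}\dist(y,y')^\theta$. The two directions are determined by $\w_0,\dots,\w_j$, and the later factors are already those of $x$. By the Markov property and \eqref{eq:contr},
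\[
\E_y\dist\big(\bB^n(x)u,\bB^n(x')u\big)^\alpha\lesssim\sum_{j<n}2^{-\alpha\theta j}\tau^{n-j}\dist(y,y')^{\alpha\theta}.
\]
Combining this with \eqref{eq:contr} and the total variation bound for $\mathbf P_y-\mathbf P_{y'}$, we obtain the Lasota--Yorke inequality
\begin{equation}\label{eq:LY}
\|\LL^nf\|_\alpha\lesssim\tau_2^n|f|_\alpha+\|f\|_\infty\qquad\text{for some }\tau_2<1 .
\end{equation}

Let $\|f\|_\alpha\le1$ and fix $u_0$. By \eqref{eq:contr}, the function $\LL^nf$ is uniformly exponentially close to $y\mapsto\LL^nf(y,u_0)$, whose H\"older norm is bounded by \eqref{eq:LY}. The spectral gap on the base then shows that the oscillation of $\LL^{2n}f$ is exponentially small. Let $\nu$ be any stationary measure. Then $\|\LL^{2n}f-\nu(f)\|_\infty$ is exponentially small, and applying \eqref{eq:LY} to $\LL^{2n}f-\nu(f)$ finishes the proof.
\end{proof}

\begin{prop}\label{prop:mart}
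Let $\xi(x)$ be a unit vector spanning $E(x)$. Then $\log\dist(\xi,L)\in L^2(\mu)$, and
\[
\log\|B(x)\xi(x)\|=\lambda+m(x)+v(\s x)-v(x),
\]
where $v\in L^2(\mu)$ and $m$ is a bounded function of $(x_i)_{i\le1}$ with $\E_ym=0$ for a.e.\ $y$.
\end{prop}

\begin{proof}
Write $\xi/\dist(\xi,L)=(z,\bar\xi)$ in $L\oplus L^\perp$, so that $\|\bar\xi\|=1$. Iterating the invariance of $E$ in the block triangular form of $B$, we get
\[
\|z(x)\|\lesssim\sum_{j\ge0}\frac{\|B_L^j(\s^{-j}x)\|}{\|\bB^j(\s^{-j}x)\,\bar\xi(\s^{-j}x)\|}.
\]
Here the remainder after $n$ steps is at most the $n$-th term times $\|z(\s^{-n}x)\|$, and so tends to $0$ in probability. The line spanned by $\bar\xi$ depends only on the past, so \eqref{eq:gap} applies to each term and gives $\int\|z\|^\alpha d\mu<\infty$. This proves the first claim.

The process $X(\s^nx)$, where $X(x)=(y,\bar\xi(x))\in\Sigma^-\times\mathbb P$, is the stationary chain with transition operator $\LL$. Let $f(y,u)=\log\|\bB(y)u\|$. Then $\log\|B\xi\|$ differs from $f(X)$ by the coboundary of $\log\dist(\xi,L)$, and $\nu(f)=\lambda$. Following Gordin's method, put $F=\sum_{n\ge0}\LL^n(f-\lambda)$ and $m=F(X\circ\s)-\LL F(X)$. Then $f(X)-\lambda=m+F(X)-F(X\circ\s)$, as required.
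\end{proof}

\section{Applications}\label{s:app}

\subsection{The limit law}
We prove Theorem \ref{A}, using Lemmas \ref{lem:alg} and \ref{lem:cancel} from the Appendix. After multiplying $B$ by a constant, we may assume that $\lambda=0$. Then for every direct sum $\rho$ of tensor powers, the cocycle $\rho(B)$ has top Oseledets space $\rho(E)$, and the pair $(\rho(\pi),\rho(B^+))$ has properties (1)--(3) of Lemma \ref{lem:quot} for $\rho(B)$. Similarly, $\wedge^kB$ has a simple top exponent, and $(\wedge^k\pi,\det B^+)$ has these properties for $\wedge^kB$. Let $G\subset\GL_k(\R)$ be the algebraic hull of $B|_E$.

\begin{lem}\label{lem:conn}
In proving Theorem \ref{A}, we may assume that $G$ is connected.
\end{lem}

\begin{proof}
Suppose that the identity component $G^\circ$ differs from $G$, and take $\rho$ and $W_{G^\circ}$ as in (H3). In a measurable frame in which $B|_E$ is $G$-valued, the $G$-orbit of $W_{G^\circ}$ defines an invariant finite set $\W(x)$ of subspaces of $\rho(E(x))$. Let $\U$ be given by Proposition \ref{prop:reg} for $\rho(B)$, and consider the finite extension
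\[
(x,U)\mapsto(\s x,\rho(B(x))U),\qquad U\in\U(y).
\]
After a continuous labeling of $\U$, this is a skew product by a locally constant function of $y$ with values in a symmetric group. So it is a finite union of irreducible subshifts of finite type. On each of them, the lift of $\mu$ is the equilibrium state of the lifted potential, $B$ is a H\"older function of the past, and the law of $\|B^n\|$ is unchanged.

The invariant set on which $U\cap\rho(E(x))\in\W(x)$ has positive measure, so it contains one of these subshifts modulo a null set. There $U\cap\rho(E)$ is an invariant field of translates of $W_{G^\circ}$, and hence $B|_E$ is conjugate into $G^\circ$. We pass to a power to restore mixing. The new hull either equals $G^\circ$ or has smaller dimension, so the procedure stops after finitely many steps.
\end{proof}

We next choose a frame with good integrability.

\begin{lem}\label{lem:frame}
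There are isomorphisms $c(x)\colon E(x)\to\R^k$, depending only on $y$, such that $\log\|c^{\pm1}\|\in L^2(\mu)$ and
\[
C(x):=c(\s x)B(x)c(x)^{-1}\in G .
\]
Moreover, $B^+$ can be chosen so that $C(x)=M(\s x)^{-1}B^+(\w)M(x)$ for a measurable map $M\colon\Sigma\to G$.
\end{lem}

\begin{proof}
Take $\rho$ and $W_G$ as in (H3). A reduction of $B|_E$ to $G$ gives an invariant field $W(x)\subset\rho(E(x))$ of translates of $W_G$. By Lemma \ref{lem:IP}, $W$ depends only on $y$ and $\rho(\pi)W$ depends only on $\w$. Composing $\pi$ with a measurable function of $\w$, and changing $B^+$ accordingly, we may assume that $\rho(\pi(y,\w))W(y)=W_G$ almost everywhere.

For a.e.\ $\w$, this identity holds for a.e.\ $y$. Let $L'$ be the subbundle $L$ associated with $\wedge^kB$. By Proposition \ref{prop:reg}, there are finitely many such futures $\w^i$ for which the linear forms $\wedge^k\pi(y,\w^i)$ have common kernel $L'(y)$ for every $y$. By compactness,
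\[
\max_i|\wedge^k\pi(y,\w^i)\,\zeta|\gtrsim\dist(\zeta,L'(y))\qquad\text{for all $y$ and $\zeta\in\wedge^k\R^d$.}
\]
Let $c(x)$ be one of the maps $\pi(y,\w^i)|_{E(x)}$ with determinant of largest modulus. Then $\|c\|$ is bounded, and $\log|\det c|\in L^2$ by Proposition \ref{prop:mart} applied to $\wedge^kB$. Hence $\log\|c^{\pm1}\|\in L^2$. Both $c$ and $\pi|_E$ carry $W$ to $W_G$. Therefore $C$ and $M=\pi c^{-1}$ take values in $G$.
\end{proof}

By (H1), $G$ is amenable, so we may use the notation of Section \ref{ss:alg}. In particular, $\alg$ is the linear span of $G$, there are at most $k$ weights $\chi\colon G\to\R$, and certain words in the weights are called admissible.

\begin{lem}\label{lem:wip}
The processes $t\mapsto n^{-1/2}\chi(C^{\lfloor nt\rfloor})$, $t\in[0,1]$, converge jointly in distribution, for the uniform norm, to a centered Brownian motion $(\beta_\chi)$.
\end{lem}

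\begin{proof}
Let $V\subset\R^k$ be a nonzero $G$-invariant subspace of dimension $j$. Then $W=c^{-1}V$ is an invariant field of subspaces of $E$. Proposition \ref{prop:reg} gives a H\"older invariant subbundle $U$ with $W\subset U\subset W\oplus S$. The cocycle $\wedge^j(B|_U)$ has a simple top exponent, equal to $0$, with Oseledets line $\wedge^jW$. By Proposition \ref{prop:mart} and Lemma \ref{lem:frame}, the function $\log|\det C|_V|$ is the sum of a bounded martingale difference and the coboundary of an $L^2$ function.

Each weight is a linear combination of functions $g\mapsto\log|\det g|_V|$, so $\chi(C)$ has the same form. All the martingales refer to the same filtration. For $v\in L^2$ we have $\max_{j\le n}|v\circ\s^j|=o(\sqrt n)$ almost surely. The lemma now follows from the functional central limit theorem for stationary ergodic martingale differences \cite[\S18]{Bil}.
\end{proof}

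\begin{proof}[Proof of Theorem \ref{A}]
Since $\|B^n|_S\|/\|B^n|_E\|\to0$ almost surely, the sequence $\log\|B^n\|-\log\|C^n\|$ is tight. So it suffices to treat $C$. Put
\[
\Phi_n(x)=\max_{\chi_0\dots\chi_{n-1}\text{ admissible}}\ \sum_{j<n}\chi_j(C(\s^jx)).
\]
Let $\mathcal S$ be the set of admissible words with no two consecutive letters equal. By Lemma \ref{lem:wip} and the continuous mapping theorem, $\Phi_n/\sqrt n$ converges to the law in Theorem \ref{A}. Since $\log\|C^{\pm1}\|\in L^2$, Lemma \ref{lem:alg}(1) gives $\log\|C^n\|\le\Phi_n+o(\sqrt n)$ almost surely. It remains to prove the matching lower bound in probability.

Fix an admissible word $\chi_1\dots\chi_s$ and times $0=t_0<\dots<t_s=1$. Put $n_i=\lfloor nt_i\rfloor$ and $g_i(x)=C^{n_i-n_{i-1}}(\s^{n_{i-1}}x)$. Let $\mathcal H$ be an orthonormal basis of $\alg$. Using Hilbert--Schmidt norms, define for $0\le j<s$
\[
D_j^2=\sum_{h_1,\dots,h_j\in\mathcal H}\|g_s\cdots g_{j+1}\,h_jg_j\cdots h_1g_1\|^2 .
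\]
Then $D_0=\|C^n\|$, and $D_{s-1}\gtrsim\exp\sum_i\chi_i(g_i)$ by Lemma \ref{lem:alg}(2). We claim that each ratio $D_j/D_{j-1}$ is tight as $n\to\infty$.

To prove this, we move the origin of time to $n_j$. For $h=(h_1,\dots,h_{j-1})$, let $P_h(x)$ be the product $g_jh_{j-1}\cdots h_1g_1$ evaluated at $\s^{-n_j}x$. It depends only on the past $y$ of $x$. Let $l=n-n_j$. For an arbitrary pair $(x,\w)\in\Sigma\times\Sigma^+$ and $T\in\alg$, put
\[
N_n(x,\w;T)^2=\sum_{h\in\mathcal H^{j-1}}\|(B^+)^l(\w)\,T\,P_h(x)\|^2 .
\]
This defines a Euclidean norm on $\alg$, because the $P_h(x)$ span a space containing an invertible matrix. By the cocycle identity,
\[
P_h(\s x)=C(x)\,P_{h'}(x)\,C(\s^{-n_j}x)^{-1},\qquad h_i'=C(\s^{n_i-n_j}x)^{-1}h_i\,C(\s^{n_i-n_j}x).
\]
These conjugations are linear automorphisms of $\alg$. Their norms and the norms of their inverses are tight, by stationarity. Hence $N_n(\s x,\w;T)$ and $N_n(x,\w;TC(x))$ agree up to a tight factor independent of $T$.

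We apply Lemma \ref{lem:cancel} to the map that equals $M(y,\w)$ when $y_0=\w_0$, and $I$ otherwise. It shows that $\|N_n\|/N_n(M)$ is tight for $\mu\times\mu^+$. This ratio depends only on $(y,\w)$, so by the local product structure it is also tight when $x=(y,\w)$ has law $\mu$. In that case $C^l(x)=M(\s^lx)^{-1}(B^+)^l(\w)M(x)$, and therefore
\[
D_j(\s^{-n_j}x)\lesssim\|M(\s^lx)^{-1}\|\,\|M(x)\|\,\|N_n\|,\qquad
D_{j-1}(\s^{-n_j}x)\gtrsim\frac{N_n(M(x))}{\|M(\s^lx)\|}.
\]
This proves the claim.

It follows that the positive part of $\sum_i\chi_i(g_i)-\log\|C^n\|$ is tight. We take the maximum over $\mathcal S$ and over a finite set of time vectors $(t_i)$. By Lemma \ref{lem:wip}, the probability that this maximum of the sums is below $\Phi_n-\e\sqrt n$ is less than $\e$, if the finite set is dense enough and $n$ is large. Thus $(\log\|C^n\|-\Phi_n)/\sqrt n\to0$ in probability.
\end{proof}

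\subsection{Large deviations}

\begin{proof}[Proof of Theorem \ref{B}]
Since $\|B^n\|\ge\|\bB^nu\|$, part (1) follows from Chebyshev's inequality and Proposition \ref{prop:mom}, applied to the exterior powers of $B$.

For (2), we apply analytic perturbation theory to Theorem \ref{thm:gap}. For small real $t$, the operator $\LL_t$ has a simple leading eigenvalue $e^{\Lambda(t)}$ with an eigenfunction close to $1$. The function $\Lambda$ is analytic, with $\Lambda(0)=0$ and $\Lambda'(0)=\int\log\|\bB(y)u\|\,d\nu=\lambda$. By positivity,
\begin{equation}\label{eq:mgf}
\E_y\|\bB^nu\|^t=\LL_t^n1(y,u)\asymp e^{n\Lambda(t)}
\end{equation}
uniformly in $n$, $y$, $u$ and small $t$.

Fix $u$, put $u_j=\bB^ju/\|\bB^ju\|$, and let $R_n=\|B^n\|/\|\bB^nu\|\ge1$. Along the orbit, $B$ preserves the flags $L\subset L\oplus\R u_j\subset\R^d$. On the last quotient, the norm of $B^i$ is at most $\|\wedge^2\bB^i\|/\|\bB^iu\|$. Expanding the product of block triangular matrices gives
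\[
R_n\lesssim\sum_{0\le i\le j\le n}\frac{\|\wedge^2\bB^i\|}{\|\bB^iu\|^2}\cdot\frac{\|B_L^{n-j}(\s^jx)\|}{\|\bB^{n-j}(\s^jx)u_j\|},
\]
where a quotient of length zero is read as $1$. We use the Markov property at times $i$ and $j$, with \eqref{eq:gap} on the two outer intervals and \eqref{eq:mgf} on the middle one. For a constant $K$ and all small $t$, this gives
\[
\E_y\big(\|\bB^nu\|^tR_n^\alpha\big)\lesssim\sum_{i\le j}(\tau e^{K|t|})^{i+n-j}e^{(j-i)\Lambda(t)}\lesssim e^{n\Lambda(t)} .
\]
So $R_n^\alpha$ has bounded mean for the probability measure proportional to $\|\bB^nu\|^t\,d\mu$. By Jensen's inequality, the mean of $R_n^t$ for this measure is bounded above and below when $|t|\le\alpha$. Hence $\int\|B^n\|^td\mu\asymp e^{n\Lambda(t)}$.

Taking $t=s/\sqrt n$ and using Theorem \ref{A}, we get $e^{s^2\Var/2}\asymp e^{s^2\Lambda''(0)/2}$ uniformly in $s\in\R$. So $\Lambda''(0)=\Var$. The last assertion follows from the local G\"artner--Ellis theorem \cite[Chapter V, Lemma 6.2]{BL}.
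\end{proof}

\begin{rem}\label{rem:GS}
Part (1) also holds for a merely continuous cocycle with continuous invariant stable and unstable holonomies. The unstable holonomy conjugates it to a continuous function $B$ of the past. The stable holonomy shows that, for a.e.\ $\w$, the space of vectors with growth rate less than $\lambda$ at $(y,\w)$ is continuous in $y$. Take its annihilator as $I(y,\w)$. The first paragraph of the proof of Proposition \ref{prop:reg} then shows that $L$ is a continuous invariant subbundle, and Proposition \ref{prop:mom} uses nothing more.
\end{rem}

\subsection{Analyticity of the exponents}

\begin{proof}[Proof of Theorem \ref{C}]
Passing to $\wedge^iB$, we may assume that $i=1$. Define $L$ and $\bB$ using $\mu_0$. The transition probabilities $g_t$ of $\mu_t$ are analytic in $t$, and so are the Markov operators defined by $g_t$ and $\bB$. By Theorem \ref{thm:gap} and perturbation theory, for small $t$ these operators have a spectral gap, and their stationary measures $\nu_t$ are analytic as functionals on H\"older functions. For every fixed $u$, the sequence $\frac1n\int\log\|\bB^nu\|\,d\mu_t$ converges to $\int\log\|\bB(y)v\|\,d\nu_t(y,v)$. For Lebesgue almost every $u$ it also converges to $\lambda_1(\bB,\mu_t)$, which is therefore analytic in $t$.

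The top exponent is upper semicontinuous in the measure. Hence the inequality $\lambda_1(B_L,\mu_t)<\lambda_1(\bB,\mu_t)$ persists for small $t$, and $\lambda_1(B,\mu_t)=\lambda_1(\bB,\mu_t)$.
\end{proof}

\section{A two-sided counterexample}\label{s:ex}

In this section we prove Theorem \ref{D}. As in the example of Bocker-Neto and Viana \cite{BoV}, we use small rotations to send the unstable direction to the stable one. We do so only up to a finite precision, and we keep the exponent large by the subharmonicity method of Herman \cite{Her,AB}.

Let $\Sigma=\{0,1\}^{\mathbb Z}$. We write $\lambda(B)$ for the top exponent of an $\SL_2(\R)$-cocycle $B$, and $R_t$ for the rotation by $t$. Let $\A_0(x)=D$ if $x_0=0$ and $\A_0(x)=F$ if $x_0=1$, where
\[
D=\begin{pmatrix}2&0\\0&1/2\end{pmatrix},\qquad F=\begin{pmatrix}0&-1\\1&1\end{pmatrix}.
\]
A finite $D$-invariant set of directions lies in $\{e_1,e_2\}$, while $Fe_1=e_2$ and $Fe_2=e_2-e_1$. So no nonempty finite set is invariant under both matrices, and $\lambda_0:=\lambda(\A_0)>0$ by Furstenberg's theorem \cite{Fur}. Fix $\theta\in(0,1)$ with $2^\theta<e^{\lambda_0/2}$. Consider the disjoint cylinders
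\[
Z_m=\{x:x_{-m-1}\dots x_{m+1}=10^m10^m1\},\qquad\mu(Z_m)=2^{-2m-3}.
\]
Call $B$ \emph{adapted} if it is locally constant, agrees with $\A_0$ outside finitely many $Z_m$, and satisfies $\lambda(B)>\lambda_0/2$.

\begin{lem}\label{lem:step}
Let $B$ be adapted and $\lambda=\lambda(B)$. Put $n=\lfloor1/(100\mu(Z_m))\rfloor$ and $N=\lfloor n^{2/3}\rfloor$. There are locally constant cocycles $B'$, equal to $B$ outside $Z_m$, such that as $m\to\infty$:
\begin{enumerate}
\item $\|B'-B\|_{C^\theta}\to0$ and $\lambda(B')\ge\lambda-o(1)$;
\item $\log\|B'^{\,2N}\|\le o(N)$ on a set of measure at least $\mu(Z_m)/2$;
\item each of the inequalities $\log\|B'^{\,n}\|\ge n\lambda-o(N)$ and $\log\|B'^{\,n}\|\le(n-2N)\lambda+o(N)$ holds on a set of measure at least $1/200$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $B$ depends only on $x_{-r},\dots,x_r$, and let $E^u,E^s$ be its Oseledets directions. Constants below may depend on $B$ but not on $m$.

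\emph{No atoms.} Let $\nu_v$ be the law of $E^u(x)$ given the block $v=x_{-r}\dots x_{r-1}$. Then $\nu_{v'}=\frac12\sum_{v\to v'}B_*\nu_v$, where the sum is over the two blocks that can precede $v'$. Suppose that these measures have atoms, and let $X_v$ be the set of atoms of $\nu_v$ whose mass is the largest over all blocks. Then $B^{-1}X_{v'}\subset X_v$ for every transition. So the $X_v$ are nonempty, have the same cardinality, and are permuted by $B$. Following the orbits of $0^\infty$ and $0^\infty10^\infty$, along which $B=\A_0$, we find that $X_{0\dots0}$ is invariant under $D$ and $F$. This is impossible. Likewise, the law of $E^s$ has no atoms.

\emph{The perturbation.} For large $m$ and $x\in Z_m$, we have
\[
E^u(x)=D^mE^u(\s^{-m}x),\qquad E^s(x)=F^{-1}D^{-m}E^s(\s^{m+1}x).
\]
On $Z_m$, the directions $E^u(\s^{-m}x)$ and $E^s(\s^{m+1}x)$ are functions of the independent sequences to the left and to the right of the word defining $Z_m$. These functions do not depend on $m$. By the theorems of Oseledets and Egorov and the absence of atoms, there is a set $\Gamma\subset Z_m$ with $\mu(\Gamma)\ge0.98\mu(Z_m)$ on which the following hold uniformly.
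\begin{itemize}
\item[(a)] $E^u(\s^{-m}x)$ is bounded away from $e_2$, and $E^s(\s^{m+1}x)$ is bounded away from $e_1$.
\item[(b)] If $x,x'\in\Gamma$ agree on $[-m-l,m+l]$, then these directions at $x$ and at $x'$ are at distance $\lesssim e^{-\lambda l}$.
\item[(c)] For $Q=B^N(\s^{-N}x)$ and $P=B^N(x)$, each of the numbers $\|P\|$, $\|Q\|$, $\|Q|_{E^u}\|$ and $\|P|_{E^s}\|^{-1}$ is $e^{\lambda N+o(N)}$.
\end{itemize}
For (b) we use that the singular directions of the products of length $l$ approximate the Oseledets directions to within $e^{-2\lambda l+o(l)}$. For (c) we use that $m=O(\log N)$.

As $F^{-1}e_2=e_1$, both $E^u(x)$ and $E^s(x)$ are within $O(4^{-m})$ of $e_1$ on $\Gamma$. Let $\phi_0(x)$ be the small angle from the first to the second. By (a), (b) and the choice of $\theta$, we have $|\phi_0|\lesssim4^{-m}$, and the $\theta$-H\"older constant of $\phi_0$ on $\Gamma$ is $\lesssim4^{-m}2^{\theta m}$. Extend $\phi_0$ to $Z_m$ with the same bounds. Put $\delta=e^{-3\lambda N}$. Replacing all sufficiently distant coordinates by $0$, we obtain a locally constant function $\phi$ with the same bounds and with $|\phi-\phi_0|\le\delta$. For $t\in[0,\delta]$, define $B_t=BR_{\phi+t}$ on $Z_m$ and $B_t=B$ elsewhere. Then $\|B_t-B\|_{C^\theta}\lesssim2^{-m}$.

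\emph{The exponent.} The cocycle induced by $B_t$ on $Z_m$ is $G(x)R_t$, where $G=B^\ell R_\phi$ and $\ell$ is the return time. By subadditivity, $\int_{Z_m}\log\|G\|\,d\mu\ge\lambda$. Write $e^{it}R_t=\zeta\Pi_++\Pi_-$, where $\zeta=e^{2it}$ and $\Pi_\pm$ are the orthogonal projections onto the complex eigenlines of the rotations. Let $w$ be a unit vector in the range of $\Pi_-$. A direct computation gives $|w^*Gw|=(\|G\|+\|G\|^{-1})/2$ for $G\in\SL_2(\R)$. For successive values $G_1,\dots,G_q$ of $G$, the polynomial
\[
p(\zeta)=w^*G_q(\zeta\Pi_++\Pi_-)\cdots G_1(\zeta\Pi_++\Pi_-)w
\]
has degree at most $q$ and satisfies $|p(0)|\ge\prod_i(\|G_i\|/2)$. For every complex $a\neq0$, the mean of $\log|1-e^{2it}/a|$ over $t\in[0,\delta]$ is at least $\log\delta-O(1)$. Factoring $p$, we get
\[
\frac1\delta\int_0^\delta\log\|G_qR_t\cdots G_1R_t\|\,dt\ge\sum_{i\le q}\log\|G_i\|-q\big(3\lambda N+O(1)\big).
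\]
Divide by $q$, integrate over $Z_m$, and let $q\to\infty$. We find $t\in[0,\delta]$ with $\lambda(B_t)\ge\lambda-O(N\mu(Z_m))$. Set $B'=B_t$. This proves (1).

\emph{The loss of growth.} Let $\Gamma'$ be the set of $x\in\Gamma$ with $\s^ix\notin Z_m$ for $0<|i|\le n$. The word defining $Z_m$ overlaps itself only at the shifts $m+1$ and $2m+2$. So, conditionally on $Z_m$, another visit in this range has probability at most $2n\mu(Z_m)+O(2^{-m})$. Hence $\mu(\Gamma')\ge0.95\mu(Z_m)$.

For $x\in\Gamma'$ we have $B'^{\,2N}(\s^{-N}x)=PR_{\phi+t}Q$, and $R_{\phi+t}$ sends $E^u(x)$ to within $2\delta$ of $E^s(x)$. Since $\det Q=1$, the component of $Q$ orthogonal to $E^u(x)$ has norm $\|Q|_{E^u}\|^{-1}$. By (c),
\[
\|PR_{\phi+t}Q\|\le\big(\|P|_{E^s}\|+2\delta\|P\|\big)\|Q\|+\|P\|\,\|Q|_{E^u}\|^{-1}\le e^{o(N)} .
\]
This proves (2).

The cocycle $B$ is one-sided, so Theorem \ref{B}(2) applies to it, with parameter $\pm n^{-1/2}$. By Chebyshev's inequality, outside a set of measure $o(1)$ we have $|\log\|B^l(\s^jx)\|-l\lambda|\le n^{3/5}$ for all $0\le j,l\le n$. With probability at least $0.99$, the orbit avoids $Z_m$ during $[0,n)$, and then $B'^{\,n}=B^n$. This gives the first inequality in (3). The sets $\s^{-i}\Gamma'$, $N\le i\le n-N$, are disjoint and have total measure at least $0.009$. On $\s^{-i}\Gamma'$, we split the product at times $i-N$ and $i+N$. The outer factors are those of $B$, and the middle one has norm $e^{o(N)}$. This gives the second inequality.
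\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Starting from $\A_0$, we apply Lemma \ref{lem:step} repeatedly to obtain adapted cocycles $\A_j$, with associated integers $n_j$ and $N_j$. At each step we take $m$ so large that the terms $o(N)$ are at most $\lambda_0N/10$. We also make the perturbations so small that $\A_j$ converges in $C^\theta$ to a cocycle $\A$ with $|\log\|\A^l\|-\log\|\A_j^l\||\le1$ for $l\le n_j$. By upper semicontinuity, $\lambda(\A)\ge\lambda_0/2$.

By Lemma \ref{lem:step}(3), there are two sets of measure at least $1/200$ on which the values of $\log\|\A^{n_j}\|$ differ by at least a constant times $n_j^{2/3}$. This proves (1). By Lemma \ref{lem:step}(2), we have $\log\|\A^{2N_j}\|\le N_j\lambda(\A)$ on a set of measure $\gtrsim N_j^{-3/2}$. This proves (2).
\end{proof}

\section{Appendix}\label{s:appendix}

\subsection{Products in amenable algebraic groups}\label{ss:alg}
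Let $G\subset\GL_k(\R)$ be a connected amenable algebraic group, with unipotent radical $G_u$ and Levi decomposition $G=R\ltimes G_u$. By amenability, $R$ is the product of a compact group $K$ and a central subgroup $\mathsf T$ of simultaneously diagonalizable matrices with positive eigenvalues. The logarithms of these eigenvalues extend to homomorphisms $\chi\colon G\to\R$ that vanish on $K$ and $G_u$. We call them the \emph{weights}.

Let $p_\chi$ be the projections onto the joint eigenspaces of $\mathsf T$. They lie in the span of $\mathsf T$ and commute with $R$. We choose an inner product for which they are orthogonal and $K$ acts by isometries. On a composition factor of $\R^k$ of dimension $j$, the logarithm of $|\det g|$ is $j\chi(g)$ for some weight $\chi$, and every weight arises in this way.

Let $\alg$ be the linear span of $G$, and let $J$ be the ideal of this algebra generated by $G_u-I$. Since $G_u$ acts trivially on composition factors, $J^k=0$. Each $g\in G$ can be written as $g=r+b$, where $r\in R$ is its Levi component and $b\in J$. We have $\|rp_\chi\|=e^{\chi(g)}$ and $|\chi(g)|\le\log\|g^{\pm1}\|$.

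A word $\chi_1\dots\chi_s$ is \emph{admissible} if
\[
p_{\chi_s}\alg\,p_{\chi_{s-1}}\cdots\alg\,p_{\chi_1}\ne0 .
\]
Deleting or repeating a letter preserves admissibility. Since $p_\chi\alg\,p_{\chi'}\subset J$ for $\chi\ne\chi'$, an admissible word changes letter fewer than $k$ times.

\begin{lem}\label{lem:alg}
Let $g_1,g_2,\ldots\in G$.
\begin{enumerate}
\item For $n\ge k$,
\[
\log\|g_n\cdots g_1\|\le\max_{\chi_1\dots\chi_n\text{ admissible}}\sum_j\chi_j(g_j)+O\Big(1+\log n+\max_{j\le n}\log\|g_j^{\pm1}\|\Big).
\]
\item If $\chi_1\dots\chi_s$ is admissible and $\mathcal H$ is a basis of $\alg$, then
\[
\max_{h_i\in\mathcal H}\|g_sh_{s-1}g_{s-1}\cdots h_1g_1\|\gtrsim\exp\sum_i\chi_i(g_i).
\]
\end{enumerate}
The implied constants do not depend on the $g_j$, and that in (1) does not depend on $n$.
\end{lem}

\begin{proof}
(1) Write $g_j=\sum_\chi r_jp_\chi+b_j$ and expand the product. A nonzero term has fewer than $k$ factors $b_j$, and the weights at its other positions form an admissible word. So there are $O(n^{2k})$ nonzero terms. Each has norm at most the product of the numbers $\|b_j\|$ and $e^{\chi_j(g_j)}$ that correspond to its factors. We fill each position occupied by some $b_j$ by repeating a neighboring letter. This produces an admissible word of length $n$, at a cost covered by the error term.

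(2) Put $J^0=\alg$. Among all choices of integers $m_i\ge0$ and elements $a_i\in J^{m_i}$ with
\[
a_sp_{\chi_s}a_{s-1}\cdots p_{\chi_1}a_0\ne0,
\]
fix one with $\sum m_i$ maximal. There are $\kappa_i\in K$ with $r_ip_{\chi_i}=e^{\chi_i(g_i)}\kappa_ip_{\chi_i}$. Then
\[
q_i:=p_{\chi_i}g_i\kappa_i^{-1}p_{\chi_i}\in e^{\chi_i(g_i)}p_{\chi_i}+Jp_{\chi_i}.
\]
Expand $a_sq_sa_{s-1}\cdots q_1a_0$. Every term that involves $J$ vanishes by maximality, so
\[
a_sq_sa_{s-1}\cdots q_1a_0=\exp\Big(\sum_i\chi_i(g_i)\Big)\,a_sp_{\chi_s}a_{s-1}\cdots p_{\chi_1}a_0 .
\]
The left side has the form $h_sg_sh_{s-1}\cdots g_1h_0$, with the $h_i$ in a bounded subset of $\alg$. The claim follows by multilinearity.
\end{proof}

\subsection{Absence of cancellation}
For a Euclidean norm $N$ on $\alg$, we write $\|N\|$ for its maximum on the unit sphere of a fixed reference inner product.

\begin{lem}\label{lem:cancel}
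Let $C\colon\Sigma\to G$ be a measurable cocycle whose algebraic hull is the connected group $G$. Let $N_n(x,\w;\cdot)$ be Euclidean norms on $\alg$ that depend measurably on $(x,\w)\in\Sigma\times\Sigma^+$. Suppose that, for a sequence $K_n(x,\w)$ that is tight for $\mu\times\mu^+$,
\[
K_n^{-1}N_n(x,\w;TC(x))\le N_n(\s x,\w;T)\le K_nN_n(x,\w;TC(x))\qquad(T\in\alg).
\]
Then $\|N_n\|/N_n(M)$ is tight for every measurable map $M\colon\Sigma\times\Sigma^+\to G$.
\end{lem}

\begin{proof}
Suppose not. Along a subsequence, there are then numbers $R_n\to\infty$ such that $N_n(M)<e^{-R_n}\|N_n\|$ with probability at least some $\delta>0$.

Let $t$ be an independent uniform variable on $[1/3,2/3]$. Diagonalize $N_n$ in an orthonormal basis, and let $Z_n(x,\w)$ be the span of the basis vectors on which $N_n$ is less than the threshold $e^{-tR_n}\|N_n\|$. This is a proper subspace of $\alg$. On the event above, $\dist(M,Z_n)\le e^{-R_n/3}$.

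With probability tending to $1$, no singular value of $N_n$ is within a factor $e^{\sqrt{R_n}}$ of the threshold. By hypothesis, the singular values at $(\s x,\w)$ and at $(x,\w)$ agree up to tight factors. So, with probability tending to $1$, the spaces $Z_n(\s x,\w)$ and $Z_n(x,\w)$ have the same dimension. Moreover, for a unit vector $T$ of the first space, $N_n(x,\w;TC(x))$ is at most a tight factor times $e^{-\sqrt{R_n}}$ times the threshold. Hence the distance between $Z_n(\s x,\w)C(x)$ and $Z_n(x,\w)$ tends to $0$ in probability.

Pass to a subsequence along which the laws of $(x,\w,Z_n)$ converge to a measure $m$. The marginal $\mu\times\mu^+$ is fixed. So, by Lusin's theorem, the integrals of bounded functions that are measurable in $(x,\w)$ and continuous in $Z$ also converge. It follows that $m$ is invariant under $(x,\w,Z)\mapsto(\s x,\w,ZC(x)^{-1})$, and that $m\{M(x,\w)\in Z\}\ge\delta$.

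We show that this last set is null, using an argument of Furstenberg \cite{Fur}. Fix a typical $\w$ and an integer $j<\dim\alg$. By the Pl\"ucker embedding, the restrictions to $j$-planes of the conditional measures of $m$ form a $C$-invariant family of measures $m_x$ on $\mathbb P(\wedge^j\alg)$. Consider the linear subspaces of $\wedge^j\alg$ that are minimal among those of positive $m_x$-measure. Two distinct ones meet in a null set. Hence those of a given dimension and of mass greater than a given positive number form a measurable invariant finite set. By (H2), each of them is $G$-invariant for a.e.\ $x$.

If $m_x\{Z:M\in Z\}>0$, then the linear space $\{\zeta:\zeta\wedge M=0\}$ contains such a minimal subspace $P\neq0$. As $P$ is $G$-invariant, every $\zeta\in P$ satisfies $\zeta\wedge Mg=0$ for all $g\in G$. But $MG=G$ spans $\alg$ and $j<\dim\alg$, so $\zeta=0$. This contradiction completes the proof.
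\end{proof}

\end{document}
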